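# Whispering Gallery Loops and the Remainder in Weyl's Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound from below the remainder $R(\lambda)$ in the two-term Weyl formula for the Dirichlet or Neumann Laplacian in an arbitrary plane domain with smooth boundary of positive curvature. On every interval $[\lambda,\lambda+\lambda^\varepsilon]$ with $\lambda$ large, both the positive and the negative part of $R$ have mean value at least

(i) $\lambda^{1/2-\varepsilon}$ if the boundary is $C^\infty$;

(ii) $c\lambda^{1/2}(\log\lambda)^{-2}$ if it is analytic.

## 0 Introduction

Ivrii [Iv] proved that $R(\lambda)=o(\lambda)$ when periodic billiard trajectories have measure zero; on this hypothesis in the plane see [A]. We ask how small $R$ can be. For the square, the Hardy–Landau theorem on the circle problem [Ha] gives $R(\lambda)\ne o(\lambda^{1/2})$. Eswarathasan, Polterovich and Toth [EPT] proved a lower bound of this order for smooth star-shaped domains with a suitable one-parameter family of periodic trajectories, such as ellipses and domains of constant width. A generic domain has no such family: its periodic trajectories are non-degenerate [PS], and each contributes only a bounded oscillation to $R$.

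We show that the exponent $1/2$ is nevertheless a lower bound for *every* smooth domain of positive curvature. I know of no earlier proof even that $R$ is unbounded for all these domains.

The oscillation comes from loops that go once around the boundary with $q$ reflections. Marvizi and Melrose [MM] showed that their lengths agree up to $O(q^{-\infty})$, and studied their contribution to the wave trace for fixed $q$ under a non-coincidence condition. Lengths near the perimeter are also studied in [B]. We let $q$ grow with $\lambda$, so that the loops interfere like an exact family, and we impose no condition on other trajectories. As in [EPT], Rellich's identity moves the trace to the boundary.

## 1 Loops near the boundary

### 1.1 Main assumptions

Let $\Omega\subset\mathbb R^2$ be bounded and convex, with $C^\infty$ boundary of curvature $\kappa>0$ and length $P$. Let $\gamma(s)$, $s\in\mathbb R$, be its counterclockwise arclength parametrization and $n$ the outer normal. We take the origin in $\Omega$, so that $\rho=\gamma\cdot n>0$.

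Put $\varsigma=-1$ for the Dirichlet and $\varsigma=1$ for the Neumann condition. Let $u_j$ be a real orthonormal eigenbasis, $-\Delta u_j=\lambda_j^2u_j$, $\lambda_j\ge0$, and set
$$
N(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad R(\lambda)=N(\lambda)-\frac{|\Omega|}{4\pi}\lambda^2-\varsigma\frac{P}{4\pi}\lambda .
$$
We put $R=0$ for $\lambda<0$, and $R_\pm=\max(\pm R,0)$.

**Theorem 1.1.** *Let $0<\varepsilon\le1$ and let $\lambda$ be sufficiently large.*

*(i) For both signs,*
$$
\lambda^{-\varepsilon}\int_\lambda^{\lambda+\lambda^\varepsilon}R_\pm(k)\,dk\ \ge\ \lambda^{1/2-\varepsilon}. \tag{1.1}
$$

*(ii) If $\partial\Omega$ is real-analytic, the right side may be replaced by $c\lambda^{1/2}(\log\lambda)^{-2}$, and the mean of $R^2$ over the same interval is at least $c\lambda(\log\lambda)^{-3}$. Here $c=c(\Omega)>0$.*

### 1.2 The billiard at small angles

Describe a ray leaving $\gamma(s)$ by its angle $\theta$ with $\gamma'(s)$. Lazutkin's coordinates [La] are
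$$
x(s)=K^{-1}\int_0^s\kappa^{2/3},\qquad v=4K^{-1}\kappa^{-1/3}\sin\frac\theta2,\qquad K=\int_0^P\kappa^{2/3}.
$$
In them the billiard map is $(x,v)\mapsto(x+v+v^3f,\ v+v^4g)$, with $f,g$ smooth up to $v=0$ and $1$-periodic in $x$. Denote its iterates by $(x_m,v_m)$, or by $(s_m,\theta_m)$.

**Lemma 1.2.** *For $0<v\le v_*$ with $v_*$ small, and $0\le m\le4/v$,*
$$
x_m=x+mv+O(v^2),\qquad v_m=v+O(v^3).
$$
*The remainders keep these bounds after any number of derivatives $\partial_x$, $v\partial_v$.*

*Proof.* Write $v=v_0u$ with $u\asymp1$. The map becomes $(x+v_0u+v_0^3\tilde f,\ u+v_0^3\tilde g)$, with $\tilde f,\tilde g$ bounded in $C^\infty$. It is $O(v_0)$-close to the identity, so by the discrete Gronwall inequality its first $O(1/v_0)$ iterates have bounded derivatives of every order. Now sum the increments of $u$, and then those of $x$. ∎

In particular, by reversibility, a trajectory whose initial angle is bounded away from $0$ and $\pi$ keeps this property for time $2P$, and makes boundedly many reflections in that time.

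Put $\zeta(v)=K^3v^2/8$ and $S_0(s,v)=s-\zeta(v)x(s)$. Then $\partial_sS_0=\cos\theta$ for the ray with coordinates $(x(s),v)$. By Lemma 1.2, $s\mapsto s_m$ is a diffeomorphism for fixed $v$, so we may define
$$
S_m(s_m,v)=S_0(s,v)+\text{the length of the first $m$ chords}.
$$
The first variation formula gives
$$
(\partial_sS_m)(s_m,v)=\cos\theta_m,\qquad(\partial_vS_m)(s_m,v)=-\zeta'(v)x(s).
$$

For $m\ge m_0\ge2/v_*$ and $\frac12\le mv\le2$, let $\Psi_m(s_0,v)=S_m(s_0+P,v)-S_0(s_0,v)$. If $s$ is the starting point of the ray with $s_m=s_0+P$, then
$$
\partial_v\Psi_m=\zeta'(v)\bigl(x(s_0)-x(s)\bigr)=\zeta'(v)\bigl(mv-1+O(v^2)\bigr),
$$
and the last bracket has $v$-derivative $m+O(v)$. Hence, for $m_0$ large, there is exactly one critical point $v^*=v^*(s_0)\sim1/m$, and
$$
\partial_v^2\Psi_m(s_0,v^*)\asymp1,\qquad|\partial_v\Psi_m|\asymp|v-v^*|. \tag{1.2}
$$

At that point $s=s_0$. So the critical value $\ell_m(s_0)$ is the length of a loop with $m$ chords based at $\gamma(s_0)$. Since $\ell_m'=\cos\theta_m-\cos\theta_0$, the numbers
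$$
t_m=\min\ell_m,\qquad T_m=\max\ell_m
$$
are lengths of periodic trajectories with $m$ reflections and winding number one. For such lengths it is proved in [MM] that
$$
T_m-t_m=O(m^{-\infty}),\qquad t_m=P-\frac{K^3}{24m^2}+O(m^{-4}), \tag{1.3}
$$
and in [MRT] that
$$
T_m-t_m=O(e^{-cm})\quad\text{if }\partial\Omega\text{ is analytic}. \tag{1.4}
$$

Increase $m_0$ if necessary. By (1.3) there is $c_1>0$ such that, for large $Q$ and $\delta=c_1Q^{-3}$,
$$
|\ell_m(s)-t_q|\ge5\delta\qquad\text{for }Q\le q\le2Q,\quad m\ge m_0,\quad m\ne q. \tag{1.5}
$$

### 1.3 Reduction to a single harmonic

Write $\hat\varphi(t)=\int e^{-ikt}\varphi(k)\,dk$ and $\varphi_\delta(k)=\delta\varphi(\delta k)$. Section 2 is devoted to the following statement.

**Proposition 1.3.** *Fix a Schwartz function $\varphi\ge0$ with $\hat\varphi(0)=1$ and $\operatorname{supp}\hat\varphi\subset[-1,1]$. There are $\alpha\in(0,\frac1{10}]$ and $c,Q_0>0$ with the following property. Suppose that $\lambda$ is large, $Q_0\le Q\le\lambda^{\alpha/8}$, and*
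$$
T_q-t_q\le\lambda^{-1}\qquad\text{for }Q\le q\le2Q. \tag{1.6}
$$
*Then at least $Q/2$ of these $q$ satisfy*
$$
\Bigl|\int R(k)\varphi_\delta(k-\lambda)e^{-it_qk}\,dk\Bigr|\ge c\lambda^{1/2}Q^{-2}. \tag{1.7}
$$

*Proof of Theorem 1.1.* We use the expansion of the wave trace at $t=0$ [Iv, Me]. It says that if $\hat\psi\in C_c^\infty$ equals $1$ near $0$ and has small support, then
$$
(\psi*dN)(k)=\frac{|\Omega|}{2\pi}k+\varsigma\frac P{4\pi}+O(k^{-1}).
$$
Thus $\psi*R=O(\log k)$. Since $\varphi_\delta=\varphi_\delta*\psi$ for small $\delta$ and even $\psi$, we get $\int R(k)\varphi_\delta(k-\lambda)\,dk=O(\log\lambda)$. With (1.7) and $R_\pm=(|R|\pm R)/2$, this yields
$$
\int R_\pm(k)\varphi_\delta(k-\lambda)\,dk\gtrsim\lambda^{1/2}Q^{-2}. \tag{1.8}
$$
By (1.5), the functions $e^{it_qk}$ are orthonormal for the measure $\varphi_\delta(k-\lambda)dk$. Bessel's inequality gives
$$
\int R(k)^2\varphi_\delta(k-\lambda)\,dk\gtrsim\lambda Q^{-3}. \tag{1.9}
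$$

Take $Q=\lfloor\lambda^{\min(\alpha/8,\,\varepsilon/6)}\rfloor$ in case (i), and $Q=\lceil C\log\lambda\rceil$ in case (ii). By (1.3) and (1.4), condition (1.6) holds with $\lambda$ replaced by any $\lambda'\in[\lambda,2\lambda]$. Integrate (1.8) and (1.9) over $\lambda'$ in the middle third of $[\lambda,\lambda+\lambda^\varepsilon]$. Values of $k$ outside $[\lambda,\lambda+\lambda^\varepsilon]$ contribute $O(\lambda^{-\infty})$, because $\delta\lambda^\varepsilon\gtrsim\lambda^{\varepsilon/2}$ and $R(k)=O(1+k^2)$. The theorem follows. ∎

## 2 The wave trace near the perimeter

### 2.1 Preliminary analysis

Let $0<\alpha\le\frac1{10}$, to be fixed in 2.6, and put
$$
\eta=\lambda^{-\alpha},\qquad Q_0\le Q\le\eta^{-1/8},\qquad Q\le q\le2Q,\qquad L=t_q.
$$
For $Q_0$ large we have $\eta\ll\delta\ll P-L\asymp Q^{-2}$. Until 2.6, $\varphi$ ranges over a bounded set of complex Schwartz functions with $\operatorname{supp}\hat\varphi\subset[-1,1]$. *Negligible* means $O(\lambda^{-\infty})$ with all derivatives, and with rapid decay in $t$ where $t$ is unbounded.

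Let $w(k)=\varphi_\delta(k-\lambda)\beta(k/\lambda)$, where $\beta\in C_c^\infty(\frac12,2)$ equals $1$ near $1$. The factor $\beta$ has a negligible effect. For real $r$ put $F_r(t)=\int e^{-ikt}w(k)k^r\,dk$. Taylor expansion of $\beta(k/\lambda)k^r$ at $k=\lambda$ shows that
$$
F_r\text{ is negligible for }|t|\ge\delta,\qquad F_r(t)=\lambda^re^{-i\lambda t}\Bigl(\hat\varphi(t/\delta)+O\bigl(\tfrac1{\lambda\delta}\bigr)\Bigr). \tag{2.1}
$$
Also, the $l$-th derivative of $e^{i\lambda t}F_r$ is $O(\lambda^r\delta^{-l})$.

By the *datum* of a function we mean its boundary value in the Dirichlet case and its normal derivative in the Neumann case. The other of the two is its *response*. Let $b_j$ be the response of $u_j$. Rellich's identity says that $\int b_j\,B_{\lambda_j}b_j\,ds=1$ for $\lambda_j>0$, where
$$
B_k=\frac{\rho}{2k^2}\quad(\varsigma=-1),\qquad B_k=\frac12\bigl(\rho+k^{-2}\partial_s\rho\,\partial_s\bigr)\quad(\varsigma=1).
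$$
In both cases we write $B_k=B^{(0)}+k^{-2}B^{(2)}$. With $D=-i\partial_s$ and $\chi$ real, define
$$
\Sigma(\chi)=\sum_jw(\lambda_j)e^{-iL\lambda_j}\int_0^PB_{\lambda_j}b_j\cdot\overline{\chi(D/\lambda_j)b_j}\,ds .
$$
We need to compute $\Sigma(1)=\sum_jw(\lambda_j)e^{-iL\lambda_j}$.

Fix a small $c_0>0$ and a partition of unity by non-negative functions,
$$
1=\chi_{\rm el}(\sigma)+\chi_{\rm tr}(\sigma)+\sum_\pm\bigl(\chi_{\rm gl}(\pm\sigma)+\chi_{\rm wg}(\pm\sigma)\bigr).
$$
Their $l$-th derivatives are $O(\eta^{-l})$, the function $\chi_{\rm tr}$ is independent of $\lambda$, and the supports are as follows.

| zone | function | support |
|---|---|---|
| elliptic | $\chi_{\rm el}$ | $\lvert\sigma\rvert\ge1+\eta$ |
| transversal | $\chi_{\rm tr}$ | $\lvert\sigma\rvert\le1-c_0$ |
| glancing | $\chi_{\rm gl}$ | $\lvert\sigma-1\rvert\le2\eta$ |
| gallery | $\chi_{\rm wg}$ | $\eta\le1-\sigma\le2c_0$ |

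For a Schwartz function $f$ on $\mathbb R\times\partial\Omega$ put
$$
\mathcal Ef(t)=\varsigma\sum_jb_j\iint\frac{\sin\lambda_j(t-t')}{\lambda_j}f(t',s)b_j(s)\,ds\,dt' .
$$
This operator is continuous into $C^\infty$, so negligible changes of $f$ are harmless. Suppose $f$ is supported in $|t|\le P/2$. By Green's formula, for $t>P/2$ the function $\mathcal Ef$ is the response of the solution of $\Box u=(\partial_t^2-\Delta)u=0$ that has datum $f$ and vanishes in the past.

For compactly supported $\chi$, the kernel $\Pi_k(s,s_0)$ of $\chi(D/k)$ is the periodization in $s$ of
$$
\frac k{2\pi}\int e^{ik\sigma(s-s_0)}\chi(\sigma)\,d\sigma. \tag{2.2}
$$
For our cutoffs and $k\asymp\lambda$, (2.2) is negligible when $|s-s_0|\ge\eta/2$. Put
$$
f^\nu_{s_0}(t,s)=\int e^{-ikt}w(k)k^{1-\nu}\Pi_k(s,s_0)\,dk,\qquad\nu=0,2.
$$
Substituting in the definition of $\mathcal E$ gives
$$
\Sigma(\chi)=\frac1{\varsigma\pi i}\sum_{\nu=0,2}\int_0^P\bigl(B^{(\nu)}\mathcal Ef^\nu_{s_0}\bigr)(L,s_0)\,ds_0. \tag{2.3}
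$$

Near $\partial\Omega$ we use coordinates $(s,y)$, where $y$ is the distance to the boundary. The metric is $dy^2+(1-\kappa y)^2ds^2$.

### 2.2 Elliptic zone

**Proposition 2.1.** $\Sigma(\chi_{\rm el})=O(\lambda^{-\infty})$.

*Proof.* Let $k=\lambda_j\asymp\lambda$, and let $\xi\in\frac{2\pi}P\mathbb Z$ satisfy $|\xi|\ge(1+\eta)k$. Put $\varrho=(\xi^2-k^2)^{1/2}\gtrsim|\xi|\eta^{1/2}$ and $Y=\varrho y$. Then
$$
e^{-i\xi s}(\Delta+k^2)e^{i\xi s}=\varrho^2(\partial_Y^2-1+G).
$$
Expand the coefficients of $G$ in powers of $Y$. Every term has size $O(\xi^2\varrho^{-3})=O(|\xi|^{-1/2})$, and each further power of $Y$ gains a factor $\varrho^{-1}$.

If $p$ is polynomial in $Y$, the equation $(\partial_Y^2-1)U=p(s,Y)e^{-Y}$ has a solution of the same form with zero datum. Start from a multiple of $e^{-Y}$, iterate, and cut off in $y$. For any $J$ this gives a function $U$ with datum $e^{i\xi s}$ and $(\Delta+k^2)U=O(|\xi|^{-J})$.

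Green's formula now gives $\int e^{i\xi s}b_j\,ds=O(|\xi|^{-J})$. So $\chi_{\rm el}(D/\lambda_j)b_j$ is negligible, while $B_{\lambda_j}b_j$ and the number of terms are polynomially bounded. ∎

### 2.3 Transversal zone

**Proposition 2.2.** *For all but $O(Q^{1/2})$ values $q\in[Q,2Q]$ we have $\Sigma(\chi_{\rm tr})=O(\lambda^{-\infty})$. The exceptional set does not depend on $\varphi$.*

*Proof.* Consider the fixed distribution
$$
W(t)=\sum_{\lambda_j>0}e^{-it\lambda_j}\int B_{\lambda_j}b_j\cdot\overline{\chi_{\rm tr}(D/\lambda_j)b_j}\,ds .
$$
Rays from the support of $\chi_{\rm tr}$ make boundedly many reflections in time $2P$, all uniformly transversal. So the parametrix for transversal reflections applies ([Ch, GM]; see [HZ] for its boundary values). It shows that for $P/2<t<2P$ the kernel of $\mathcal E$, composed with this cutoff, is a finite sum of classical Lagrangian distributions associated with iterates of the billiard map.

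The variable dual to $t$ does not vanish on these Lagrangians. Hence they have local phase functions of the form $k(\Phi-t)$, with $\Phi$ independent of $k$ and $t$. Apply $B^{(\nu)}$, restrict to the diagonal and integrate. On $(P/2,2P)$, and modulo $C^\infty$, we find that $W$ is a finite sum of integrals
$$
\int_0^\infty\!\!\int e^{ik(\Phi(\vartheta)-t)}a(\vartheta,k)\,d\vartheta\,dk.
$$
Here $\Phi$ is smooth and real, and $a$ is a symbol in $k$, compactly supported in $\vartheta\in\mathbb R^d$ for some $d$.

We use Yomdin's quantitative Sard theorem [Yo]. For every $r$, the values of $\Phi$ at the points of a compact set where $|\nabla\Phi|\le\delta$ can be covered by $O(\delta^{-d/r})$ intervals of length $\delta$. Take $r=6d$. The $t_q$ are $5\delta$-separated, so after discarding $O(Q^{1/2})$ values of $q$ we have, for each of the phases,
$$
|\Phi-L|\le2\delta\ \Longrightarrow\ |\nabla\Phi|\ge\delta\qquad\text{on }\operatorname{supp}a.
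$$

Up to a negligible error,
$$
\Sigma(\chi_{\rm tr})=\frac1{2\pi}\int\hat\varphi(\tau/\delta)e^{-i\lambda\tau}W(L-\tau)\,d\tau.
$$
The smooth part of $W$ contributes $O((\lambda\delta)^{-\infty})$. The other terms reduce to $\iint w(k)e^{ik(\Phi-L)}a\,d\vartheta\,dk$, which we split with a cutoff in $(\Phi-L)/\delta$. Where $|\Phi-L|\ge\delta$, the $k$-integral is negligible as in (2.1). Where $|\Phi-L|\le2\delta$, each integration by parts in $\vartheta$ gains $(\lambda\delta^2)^{-1}$. ∎

### 2.4 Glancing zone

We show that waves in this zone run along the boundary with speed $1+O(\eta)$, and so have not returned at time $L$. The proof commutes vector fields through the equation, as in the theory of conormal regularity (see for example [MR]).

Let $0\le\beta_1\le1$ be a cutoff in $y$, supported in the collar and equal to $1$ near $y=0$. Put $V=\beta_1(y)\partial_s$. Then $|V|<1$ in $\Omega$, so $\Delta-V^2$ is elliptic in the interior. Let $\mathsf d$ be smooth and positive in $\Omega$, and equal to $y$ near the boundary. Unmarked norms are those of $L^2$.

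**Lemma 2.3.** *If $\psi\in C^\infty(\overline\Omega)$ has zero datum, then*
$$
\|\mathsf d\,\nabla^2\psi\|\lesssim\|(\Delta-V^2)\psi\|+\|\psi\|_{H^1}.
$$

*Proof.* First let $-\psi''+y\psi=f$ on the half-line, with $\psi(0)=0$ or $\psi'(0)=0$. The form $\int(|\psi'|^2+y|\psi|^2)$ controls $\|\psi\|_{H^1}^2$, so $|\psi(0)|\lesssim\|f\|$. Integration by parts gives
$$
\|\psi''\|^2+\|y\psi\|^2+2\|y^{1/2}\psi'\|^2=\|f\|^2+|\psi(0)|^2\lesssim\|f\|^2 .
$$
By Fourier transformation in $s$ and scaling, on the half-plane and for $c>0$ we get
$$
\|\psi_{yy}\|+\|y\psi_{ss}\|+\|y^{1/2}\psi_{ys}\|\lesssim\|(\partial_y^2+cy\partial_s^2)\psi\|.
$$
Near a boundary point $s_1$,
$$
\Delta-V^2=\partial_y^2+(2\kappa(s_1)+o(1))\,y\,\partial_s^2+\text{first order terms}.
$$
The $o(1)$ term can be absorbed. We conclude using interior ellipticity and a partition of unity that is independent of $y$ near $y=0$. ∎

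**Proposition 2.4.** $\Sigma(\chi_{\rm gl})=O(\lambda^{-\infty})$.

*Proof.* Fix $s_0$ and $|t_0|\le3\delta$. Let $\mathcal G$ be the class of data $e^{i\lambda(s-t)}a(t,s)$ with
$$
\operatorname{supp}a\subset\{|t-t_0|+|s-s_0|\le4\eta\},\qquad|\nabla^la|\le C_l(\lambda\eta)^l .
$$
By (2.1), (2.2) and a partition of unity in $t$, the datum $f^\nu_{s_0}$ is, up to a negligible error, $\lambda^C$ times a sum of $O(\eta^{-1})$ such data. Let $u$ be the solution with datum $f\in\mathcal G$. By (2.3), it suffices to show that $u$ and its first two spatial derivatives are $O(\lambda^{-\infty})$ at $(L,\gamma(s_0))$.

*Step 1: commutators.* Put
$$
\mu=\beta_1(y)\bigl(e^{2\pi i(s-s_0-t+t_0)/P}-1\bigr),\qquad Z=\partial_t+V,\qquad Y=\mu\,\partial_t .
$$
Near the boundary, $Z$ and $Y$ commute with each other and with $\partial_y$, and they annihilate $\mathsf d$. In particular they preserve the condition of zero datum. They also map $\mathcal G$ into $\lambda\eta\,\mathcal G$, since $\mu=O(\eta)$ on the support and $\lambda\eta^2\ge1$.

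Let $\mathcal C$ be the class of operators $D_1Z+\mathsf dD_2+D_1'$, where $D_1,D_1',D_2$ are differential operators in space-time with smooth coefficients and orders at most $1,1,2$. By the preceding remarks, $\mathcal C$ is stable under commutation with $Z$ and $Y$.

Near the boundary put $g=(1-\kappa y)^{-2}=1+O(y)$. The principal parts of $[\Box,Z]$ and $[\Box,Y]$ there are
$$
g_s\,\partial_s^2\qquad\text{and}\qquad2\mu_t\,\partial_t(\partial_t+g\,\partial_s).
$$
So both commutators belong to $\mathcal C$.

At a fixed time write $\|\psi\|_1=\|\psi\|+\|\partial_t\psi\|+\|\nabla\psi\|$. Use Lemma 2.3 with the identities $\partial_t=Z-V$ and $\Delta-V^2=(\partial_t-V)Z-\Box$. For $\psi$ with zero datum this gives
$$
\|C\psi\|\lesssim\|\Box\psi\|+\|Z\psi\|_1+\|\psi\|_1,\qquad C\in\mathcal C. \tag{2.4}
$$

*Step 2: energy.* Let $\beta_2(y)$ be a cutoff equal to $1$ near $0$ and supported where $\beta_1=1$. Subtract from $u$ the function $\beta_2f$ (Dirichlet) or $-y\beta_2f$ (Neumann). The result $\psi$ has zero datum and vanishes in the past. For every word $A$ of length at most $l$ in $Z,Y$ it satisfies $\|A\Box\psi\|\lesssim\lambda^2(\lambda\eta)^l$.

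Let $E_l=\sum_{|A|\le l}\|A\psi\|_1$. By Step 1,
$$
\Box A\psi=A\Box\psi+\sum_{|A'|<|A|}C_{A'}A'\psi,\qquad C_{A'}\in\mathcal C.
$$
Induction on $l$ using (2.4) gives $\|\Box A\psi\|\lesssim\lambda^2(\lambda\eta)^l+E_l$ for $|A|\le l$. The energy inequality and Gronwall's lemma then yield $E_l\lesssim\lambda^2(\lambda\eta)^l$ for $t\le P$.

Since $\mu^{l+1}\partial_t^{l+1}=(Y-l\mu_t)\mu^l\partial_t^l$, it follows that
$$
\|\mu^l\partial_t^lu(L)\|_{H^1}\le C_l\lambda^2(\lambda\eta)^l. \tag{2.5}
$$

*Step 3: conclusion.* On amplitudes of class $\mathcal G$, the operator $\lambda^{-1}\partial_t$ gains a factor $\eta$. A truncated Neumann series therefore gives $\tilde f\in\mathcal G$ with $f-\lambda^{-l}\partial_t^l\tilde f\in\eta^l\mathcal G$. Apply (2.5) to $\tilde f$, and its case $l=0$ to the difference. We get $\|\mu^lu(L)\|_{H^1}\le C_l\lambda^2\eta^l$.

Also $\|\mu^lu(L)\|_{H^7}\le C_l\lambda^C$, with $C$ independent of $l$. Interpolation and the embedding $H^4\subset C^2$ give $\|\mu^lu(L)\|_{C^2}\le C_l\lambda^C\eta^{l/2}$.

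At $(L,\gamma(s_0))$ we have $|\mu|\asymp|P-L+t_0|\asymp Q^{-2}\ge\eta^{1/4}$. So $u$ and its first two derivatives are $O(\lambda^{C+1}\eta^{l/4})$ there, and $l$ is arbitrary. ∎

### 2.5 Gallery zone

**Proposition 2.5.** *Assume (1.6). There is $C$, independent of $\alpha$, such that*
$$
\Sigma(\chi_{\rm wg})=\lambda^{1/2}\hat\varphi(0)\,e^{i\pi/4}(-\varsigma i)^q\int_0^Pe^{i\lambda(\ell_q(s)-L)}g_q(s)\,ds+O(\eta^{-C}), \tag{2.6}
$$
*where $g_q$ is positive and $g_q\asymp q^{-2}$.*

*Proof.* Call a family of functions *tame* if each of its derivatives is $O(\eta^{-C})$ uniformly in $m$, with $C$ depending only on the order of the derivative. A tame symbol is a formal series in $k^{-1}$ with tame coefficients.

*Step 1: decomposition into beams.* Let $\Xi=(x(s)-x(s_0))/(s-s_0)>0$. Let $\beta_0(s-s_0)\ge0$ be a cutoff equal to $1$ near $s=s_0$ and supported where $|s-s_0|\le P/4$ and $|x(s)-x(s_0)|\le\frac14$. The substitution $\sigma=1-\zeta(v)\Xi$ turns (2.2), up to a negligible error, into
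$$
\frac k{2\pi}\int e^{ik(S_0(s,v)-S_0(s_0,v))}a\,dv,\qquad a=\beta_0\,\chi_{\rm wg}(1-\zeta\Xi)\,\Xi\,\zeta'(v). \tag{2.7}
$$
The amplitude $a$ is tame and non-negative. If $c_0$ is small, then $\eta^{1/2}\lesssim v<1/(2m_0)$ on its support. Fix $v$ and put $M=\lfloor3/v\rfloor$.

*Step 2: one chord.* For $0\le m\le M$, consider the chords from $s_m$ to $s_{m+1}$. Write their directions as $e(\omega)=(\cos\omega,\sin\omega)$. By Lemma 1.2, $d\omega/ds_m=\kappa+O(v)$. So $\omega$ parametrizes these chords, and $ds_m/d\omega\asymp ds_{m+1}/d\omega\asymp1$.

Put $\phi_m(\omega)=S_m(s_m,v)-\gamma(s_m)\cdot e(\omega)$ and
$$
U_m(z)=\Bigl(\frac k{2\pi}\Bigr)^{1/2}\int e^{ik(z\cdot e(\omega)+\phi_m(\omega))}c_m(\omega)\,d\omega .
$$
For any compactly supported $c_m$, this solves $(\Delta+k^2)U_m=0$ exactly.

The $\omega$-derivative of the phase is $(z-\gamma(s_m))\cdot e'(\omega)$, the signed distance from $z$ to the line of the chord. For $z\in\partial\Omega$ its modulus is comparable to $|z-\gamma(s_m)|\,|z-\gamma(s_{m+1})|$, because circles through three points of $\partial\Omega$ have radius $\asymp1$. The critical points therefore correspond to chords that leave $z$ or arrive at $z$, and they are at distance $\gtrsim v$ from each other. The second derivatives of the phase at these points are
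$$
\sin\theta_m\frac{ds_m}{d\omega}\asymp v\qquad\text{and}\qquad-\sin\theta_{m+1}\frac{ds_{m+1}}{d\omega}\asymp-v .
$$

So stationary phase applies, with constants polynomial in $\eta^{-1}$. The boundary value of $U_m$ is the periodization of a departing wave with phase $S_m$ and an arriving wave with phase $S_{m+1}$. Their leading amplitudes are
$$
e^{i\pi/4}c_m\Bigl(\sin\theta_m\frac{ds_m}{d\omega}\Bigr)^{-1/2},\qquad e^{-i\pi/4}c_m\Bigl(\sin\theta_{m+1}\frac{ds_{m+1}}{d\omega}\Bigr)^{-1/2}. \tag{2.8}
$$
For the normal derivative, multiply these by $-ik\sin\theta_m$ and $ik\sin\theta_{m+1}$ respectively. The lower terms are obtained from $c_m$ by differential operators with tame coefficients.

*Step 3: all chords.* The leading multipliers have tame inverses, so we can determine formal series $c_m$ successively by two requirements:

- the departing wave of $U_0$ has datum $e^{ikS_0}a$;
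- the data of the departing wave of $U_m$ and the arriving wave of $U_{m-1}$ cancel.

In the Neumann case the $c_m$ have a common factor $k^{-1}$. By (2.8), their coefficients satisfy
$$
c_{m,j}=-\varsigma i\,\mathcal T_mc_{m-1,j}+\sum_{j'<j}D_{m,j,j'}\mathcal T_mc_{m-1,j'} .
$$
Here $\mathcal T_m$ transports half-densities $c\,|d\omega|^{1/2}$ from one chord to the next, and the $D_{m,j,j'}$ are differential operators with tame coefficients.

A product $\mathcal T_m\cdots\mathcal T_{m'}$ is the transport by a single diffeomorphism. By Lemma 1.2, this diffeomorphism and its inverse are tame, *uniformly in the number of factors*. Solving the recursion in $m$ writes $c_{m,j}$ as a sum of $O(M)=O(\eta^{-1/2})$ such transports, applied to initial terms or to terms involving only $j'<j$. By induction on $j$, all $c_{m,j}$ are tame.

*Step 4: the wave equation.* Truncate the series at a fixed large order $J$ and put
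$$
u(t,z)=\frac1{2\pi}\int e^{-ik(t+S_0(s_0,v))}w(k)k^{2-\nu}\sum_{m=0}^MU_m(z)\,dk .
$$
Then $\Box u=0$. Each chord differs in length from its arc by $O(v^3)$, so on the supports of the amplitudes
$$
S_m(s,v)-S_0(s_0,v)=s-s_0+O(v^2). \tag{2.9}
$$
We have $s-s_0\ge-P/4$ there, and $\operatorname{diam}\Omega\le P/2$. By (2.1), $u$ is therefore negligible in $\Omega$ for $t\le-P$. The last arriving wave has $s-s_0\ge2P$, so it is negligible for $t\le P$.

Thus for $t\le P$ the datum of $u$ is the $v$-component of $f^\nu_{s_0}$ given by (2.7), up to an error $O(\lambda^{r+4-J}\eta^{-C})$ in $C^r$. The mixed problem is well posed with a fixed loss of derivatives. For $J$ large we may therefore use the response of $u$ in (2.3), with a total error $O(\eta^{-C})$.

We evaluate it at $t=L$ and $s\in s_0+P\mathbb Z$. By (2.9) and (2.1), only $s=s_0+P$ contributes. There the $m$-th amplitude vanishes unless $\frac23\le mv\le\frac43$, because of the support of $\beta_0$. Hence
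$$
\Sigma(\chi_{\rm wg})=\sum_m(-\varsigma i)^m\iiint w(k)\,k\,e^{ik(\Psi_m(s_0,v)-L)}A_m\,dv\,dk\,ds_0+O(\eta^{-C}),
$$
where $m_0\le m\lesssim\eta^{-1/2}$ and the lower terms of the symbols are included in the error. By (2.8),
$$
A_m=\frac{\rho(s_0)}{2\pi^2}\,\Theta\,a\,\Bigl(\frac{\sin\theta_0}{\sin\theta_m}\frac{ds}{ds_m}\Bigr)^{1/2}\ge0,\qquad
\Theta=\begin{cases}\sin\theta_m,&\varsigma=-1,\\ \sin^2\theta_m/\sin\theta_0,&\varsigma=1.\end{cases}
$$
Here $s$ is the starting point of the ray that ends at $s_m=s_0+P$.

*Step 5: the loops.* Apply stationary phase in $v$, using (1.2). We obtain
$$
\Sigma(\chi_{\rm wg})=e^{i\pi/4}\sum_m(-\varsigma i)^m\int_0^PF_{1/2}\bigl(L-\ell_m(s_0)\bigr)g_m(s_0)\,ds_0+O(\eta^{-C}),
$$
where $g_m=(2\pi/\partial_v^2\Psi_m)^{1/2}A_m$ at $v=v^*$. The terms with $m\ne q$ are negligible by (1.5) and (2.1).

For $m=q$, the critical point has $s=s_0$ and $\zeta\Xi\asymp q^{-2}$, so $2\eta\le\zeta\Xi\le c_0$. Both cutoffs in $a$ equal $1$ there. Hence $a\asymp\Theta\asymp q^{-1}$ and $g_q\asymp q^{-2}$. Finally, $0\le\ell_q-L\le\lambda^{-1}$ by (1.6), so (2.1) gives (2.6).

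Only a fixed number of tame bounds were used. Therefore $C$ does not depend on $\alpha$. ∎

### 2.6 Calculations and end of the proof

*Proof of Proposition 1.3.* Reversing the orientation of $\partial\Omega$ exchanges $\sigma$ and $-\sigma$ and reverses the loops. So Propositions 2.4 and 2.5 also hold for $\chi_{\rm gl}(-\sigma)$ and $\chi_{\rm wg}(-\sigma)$, with the same $\ell_q$ and the same constant phase factor.

Choose $\alpha=\min(\frac1{10},\frac1{4C})$, with $C$ from Proposition 2.5. Since $0\le\lambda(\ell_q-L)\le1$, the integral in (2.6) has real part $\gtrsim Q^{-2}$ for either orientation. Add up all the zones. For every $q$ not excluded in Proposition 2.2 we get
$$
\Sigma(1)=\lambda^{1/2}\hat\varphi(0)\,G_q+O(\lambda^{1/4}),\qquad|G_q|\gtrsim Q^{-2}. \tag{2.10}
$$
If $Q_0$ is large, there are at least $Q/2$ such $q$.

Now let $\varphi$ be the function in Proposition 1.3, and define $\tilde\varphi$ by
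$$
\hat{\tilde\varphi}(t)=\frac{\hat\varphi(t)}{i(\delta t-L)}.
$$
These functions form a bounded set of the kind allowed in 2.1. The function $H(k)=\tilde\varphi_\delta(k-\lambda)e^{-iLk}$ satisfies $H'(k)=\varphi_\delta(k-\lambda)e^{-iLk}$.

The Fourier transform of $H$ vanishes near $0$, and $H$ is negligible for $k\le0$. So the two Weyl terms contribute $O(\lambda^{-\infty})$, and integration by parts gives
$$
\int R(k)\varphi_\delta(k-\lambda)e^{-iLk}\,dk=-\sum_jH(\lambda_j)+O(\lambda^{-\infty}).
$$
By (2.10) applied to $\tilde\varphi$, this equals $\lambda^{1/2}G_q/(iL)+O(\lambda^{1/4})$. Since $Q^2\le\lambda^{1/40}$, inequality (1.7) follows. This also completes the proof of Theorem 1.1. ∎

**Remark 2.6.** The loss relative to $\lambda^{1/2}$ comes only from condition (1.6). If $T_q=t_q$ for all large $q$, as for an ellipse, then $Q$ may be kept fixed. In that case (1.1) holds with $c\lambda^{1/2}$ on the right, which is the order found in [EPT].

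**Problem 2.7.** The argument does not decide whether $R(\lambda)\ne o(\lambda^{1/2})$ for every smooth domain of positive curvature. It also leaves open whether $R$ must be unbounded when the curvature vanishes or changes sign.
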